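# The cohomology and tensor-triangular geometry of the higher Verlinde categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Benson and Etingof describing the cohomology ring of the higher Verlinde category $\mathrm{Ver}_{p^{n+1}}$, for all $p$ and $n$, together with its mixed $(\ell,p)$ analogue. We deduce it from a fully faithful embedding of the derived category into a localised derived category of a truncated divided power algebra. We also show that the stable category of $\mathrm{Ver}_{p^{n+1}}$ is stratified by its cohomology ring. One ingredient is the character formula given by the multiplicity-free lift of the $(\ell,p)$-Jones–Wenzl idempotents to characteristic zero.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. The higher Verlinde categories $\mathrm{Ver}_p\subset \mathrm{Ver}_{p^2}\subset\cdots$ were constructed in [BE1, BEO, Co]. By a theorem of Coulembier and Flake [CF], every finite symmetric tensor category over $k$ admits a symmetric tensor functor to one of them.

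Consider the following algebras, graded by $\mathbb Z[1/p]$:

- for $p=2$, the algebra $k[x_1,\dots,x_n]$ with $|x_i|=1-2^{-i}$;
- for $p$ odd, the algebra $k[x_1,\dots,x_n]\otimes\Lambda(\xi_1,\dots,\xi_n)$ with $|x_i|=2-2p^{-i}$ and $|\xi_i|=1-2p^{-i}$.

Let $\mathcal E_n(p)$ be the subalgebra spanned by the monomials of integer degree.

**Conjecture** (Benson–Etingof [BE2, §1]). *There is an isomorphism of graded algebras $\mathrm{Ext}^*_{\mathrm{Ver}_{p^{n+1}}}(\mathbf 1,\mathbf 1)\cong\mathcal E_n(p)$. The inclusion $\mathrm{Ver}_{p^n}\subset\mathrm{Ver}_{p^{n+1}}$ induces the inclusion $\mathcal E_{n-1}(p)\subset\mathcal E_n(p)$.*

### Previous results

Benson and Etingof verified the isomorphism for $n\le1$ and for $(p,n)=(2,2)$. They checked it by computer in a bounded range of degrees for $(p,n)=(2,3),(2,4),(3,2),(3,3),(5,2)$. In general they proved that the cohomology ring is finitely generated of Krull dimension $n$, and that each $\mathrm{Ext}^*(\mathbf 1,X)$ is a finite module over it. For $p=2$ they also found its rank over a system of parameters.

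They further raised the question of whether this ring stratifies the stable category. The recent preprint [V8] computes the Balmer spectrum of the stable category of $\mathrm{Ver}_8^+$, the first case in which it is nontrivial. To my knowledge, both the conjecture and the question have remained open in general.

### New results

**Theorem A.** *The Benson–Etingof conjecture holds for all $p$ and $n$. Moreover, the mixed Verlinde category $\mathrm{Ver}^\zeta_{p^{(n+1)}}$ of [STWZ, Dé] also has cohomology ring $\mathcal E_n(p)$.*

Let $\mathcal V$ be one of these categories, with $n\ge1$ and quantum characteristic $\ell$. Thus $\ell=p$ for $\mathrm{Ver}_{p^{n+1}}$. Put
$$H=k[u_0,\dots,u_n]/(u_0^\ell,u_1^p,\dots,u_n^p).$$
In §3 we define a category $\mathcal L$ by inverting the periodicity class of the last variable in the bounded derived category of graded $H$-modules.

**Theorem B.** *There is a fully faithful exact functor $\Phi:D^b(\mathcal V)\to\mathcal L$ with $\Phi(\mathbf 1)=k$. For $\mathcal V=\mathrm{Ver}_{p^{n+1}}$ it is symmetric monoidal.*

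**Theorem C.** *Let $n\geq 1$, let $\mathcal V$ be $\mathrm{Ver}_{p^{n+1}}$ or its even part $\mathrm{Ver}^+_{p^{n+1}}$, and put $\mathcal E=\mathcal E_n(p)$.*

1. *Cohomological support satisfies $\operatorname{supp}(X\otimes Y)=\operatorname{supp}X\cap\operatorname{supp}Y$ for all $X,Y\in\operatorname{Ind}D^b(\mathcal V)$.*
2. *Support gives a bijection between the localising tensor ideals of $\operatorname{Ind}D^b(\mathcal V)$ and the subsets of the homogeneous spectrum $\operatorname{Spec}^h\mathcal E$. Those of the stable category of $\operatorname{Ind}\mathcal V$ correspond to the subsets of $\operatorname{Proj}\mathcal E$.*
3. *The Balmer spectra of $D^b(\mathcal V)$ and of the stable category of $\mathcal V$ are $\operatorname{Spec}^h\mathcal E$ and $\operatorname{Proj}\mathcal E$. Thick tensor ideals correspond to specialisation-closed subsets.*

As observed in [BE2], $\operatorname{Proj}\mathcal E$ is homeomorphic to a weighted projective space of dimension $n-1$.

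### Method

Martin and Spencer [MS], extending Burrull, Libedinsky and Sentinelli [BLS], study an $(\ell,p)$-Jones–Wenzl idempotent by lifting it to characteristic zero. There it is a multiplicity-free sum of classical idempotents, and multiplicity one forces the modular answer.

We apply the resulting character formula to the projective objects of $\mathcal V$, which are images of such idempotents. After taking invariants under $u_0,\dots,u_{n-1}$, multiplicity one forces the image to split exactly as its lift does, with one Jordan block of $u_n$ for each classical summand (Lemma 4.1). This computes the cohomology of these objects in $\mathcal L$. A weight estimate then extends the comparison from projectives to all objects.

Restricting tilting modules to unipotent subgroups in order to study $\mathrm{Ver}_{p^n}$ is an idea that also appears in [CF].

## 2. Recollections

Fix a root of unity $\zeta\in k^\times$. Either $\zeta=1$ and $\ell=p$ (the *classical case*), or $\zeta\ne\pm1$ and $\ell$ is the order of $\zeta^2$. Put $p^{(0)}=1$ and $p^{(i)}=\ell p^{i-1}$ for $i\geq1$. The categories with $n=0$ are semisimple, so we fix $n\ge1$ and put
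$$r=p^{(n)},\qquad q=p^{(n+1)}=pr.$$

We use finite-dimensional type 1 modules for Lusztig's quantum $\mathfrak{sl}_2$ at $\zeta$, or rational $SL_2$-modules in the classical case. Write $\Delta(i)$ and $T(i)$ for the Weyl and indecomposable tilting modules, and $\mathcal T$ for the category of tilting modules.

A nonzero weight vector killed by all divided powers $E^{(a)}$, $a>0$, has weight $w\ge0$ and generates a quotient of $\Delta(w)$. The modules with weights at most a given integer form a highest weight category. See [APW, Do] for these standard facts. We also use the following results.

**(T1)** [MS; STWZ, Prop. 3.3]. The category $\mathcal T$ is the additive Karoubi envelope of the Temperley–Lieb category, and $T(i)$ is the image of the $(\ell,p)$-Jones–Wenzl idempotent on $i$ strands. Let $i+1=\sum_{t\le b}a_tp^{(t)}$ be the $(\ell,p)$-expansion, with $a_b\neq0$, and put
$$I_i=\{a_bp^{(b)}\pm a_{b-1}p^{(b-1)}\pm\dots\pm a_0-1\}.$$
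The lift of the idempotent has one classical summand for each element of the set $I_i$. Thus $\operatorname{ch}T(i)=\sum_{j\in I_i}\operatorname{ch}\Delta(j)$, and $\dim\operatorname{Hom}(\Delta(j),T(i))$ is $1$ for $j\in I_i$ and $0$ otherwise.

**(T2)** [BEO, STWZ]. The direct sums of the $T(i)$ with $i\ge p^{(m)}-1$ form a thick tensor ideal $\mathcal I_m$. It is generated by $\mathrm{St}_m=T(p^{(m)}-1)=\Delta(p^{(m)}-1)$.

**(T3)** [BEO, Prop. 3.5; Dé, §2]. Let $\overline{\mathcal T}=\mathcal T/\mathcal I_{n+1}$. Let $\mathcal T_0\subset\mathcal T$ consist of the direct sums of the $T(i)$ with $i\le q-2$. Then $\mathcal T_0\to\overline{\mathcal T}$ is an equivalence of additive categories.

**(T4)** [BEO, STWZ, Dé]. Put $P=\bigoplus_{i=r-1}^{q-2}T(i)$. The category $\mathcal V=\mathrm{Ver}^\zeta_q$ of finite-dimensional right $\operatorname{End}(P)$-modules is a finite tensor category. The functor
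$$F=\operatorname{Hom}_{\overline{\mathcal T}}(P,-):\overline{\mathcal T}\to\mathcal V$$
is fully faithful and monoidal, and is symmetric in the classical case. It sends $\mathcal I_n$ to projective objects, which are also injective.

## 3. The category $\mathcal L$

### 3.1. Definition

Let $H_m$ be the algebra spanned by the $E^{(a)}$ with $0\le a<p^{(m)}$, where $E^{(a)}$ has weight $2a$. Put $u_i=E^{(p^{(i)})}$ and $u=u_n$. The quantum Lucas theorem gives
$$H:=H_{n+1}=k[u_0,\dots,u_n]/(u_0^\ell,u_1^p,\dots,u_n^p)=H'\otimes\overline H,$$
where $H'=H_n$ and $\overline H=k[u]/(u^p)$.

The finite-dimensional $\mathbb Z$-graded $H_m$-modules form a rigid monoidal category, with
$$E^{(c)}(x\otimes y)=\sum_{a+b=c}\zeta^{\,b(a+\operatorname{wt}x)}E^{(a)}x\otimes E^{(b)}y .$$
Restriction from $\mathcal T$ is monoidal. The Weyl module $\mathrm{St}_m$ is free over $H_m$ on its lowest weight vector. Since projectives form a tensor ideal and $H_m$ is local, (T2) shows that
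$$\text{every object of }\mathcal I_m\text{ is free over }H_m. \tag{1}$$

Let $\mathcal M$ be the category of finite-dimensional graded $H$-modules. Let $k\langle w\rangle$ be the trivial module in weight $w$. Then $M\langle w\rangle=M\otimes k\langle w\rangle$ is the usual grading shift. The exact sequence
$$0\to k\langle2q\rangle\to\overline H\langle2r\rangle\xrightarrow{\,u\,}\overline H\to k\to0$$
defines a morphism $z:k\to\omega:=k\langle2q\rangle[2]$ in $D^b(\mathcal M)$. Put $z_X=X\otimes z:X\to X\otimes\omega$. Since $\zeta^{2q}=1$ and the cohomological shift is even, we have $z\otimes\omega=\omega\otimes z$.

Let $\mathcal N$ be the thick subcategory generated by the cones of all the $z_X$, and define
$$\mathcal L=D^b(\mathcal M)/\mathcal N.$$
The next lemma is a form of central localisation [Ba2]. We include the proof because $\mathcal M$ need not be symmetric.

**Lemma 3.1.** *We have $\operatorname{Hom}_{\mathcal L}(X,Y)=\varinjlim_c\operatorname{Hom}_{D^b(\mathcal M)}(X,Y\otimes\omega^{\otimes c})$, with transition maps given by $z$.*

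*Proof.* Fix $Y$ and call the right side $h(X)$. This is a cohomological functor. Tensoring with $\omega$ gives a bijection $h(X)\to h(X\otimes\omega)$, which is inverse to $h(z_X)$ by naturality of $z$. Hence $h$ vanishes on $\mathcal N$.

If $s:Y\to Y'$ has cone in $\mathcal N$, then $h(s)$ is therefore bijective. The class of $\mathrm{id}_Y$ lies in its image, so some power $Y\to Y\otimes\omega^{\otimes c}$ of $z$ factors through $s$. Thus every fraction can be written with a power of $z$ as denominator. Likewise, any morphism killed by such an $s$ is killed by a power of $z$. ∎

Let $X^\vee$ be the dual of $X$ for which $X^\vee\otimes-$ is right adjoint to $X\otimes-$. The lemma gives
$$\operatorname{Hom}_{\mathcal L}(X,Y)\cong\operatorname{Hom}_{\mathcal L}(k,X^\vee\otimes Y).\tag{2}$$
If $M$ is a free $H$-module, then $z_M=0$, so $M=0$ in $\mathcal L$. By (1), restriction $\mathcal T\to\mathcal L$ kills $\mathcal I_{n+1}$.

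### 3.2. The cohomology of $\mathcal L$

Put $S^{d,w}=\operatorname{Hom}_{\mathcal L}(k,k\langle w\rangle[d])$. By Lemma 3.1,
$$S=\bigoplus_{d,w}S^{d,w}=\mathrm{Ext}^*_H(k,k)[z^{-1}].$$
By the Künneth formula, $\mathrm{Ext}_H^*(k,k)$ has generators
$$\lambda_i\text{ of bidegree }(1,2p^{(i)}),\qquad z_i\text{ of bidegree }(2,2p^{(i+1)})\qquad(0\le i\le n),$$
with $z_n=z$. The $z_i$ are central and distinct $\lambda_i$ anticommute. We have $\lambda_i^2=z_i$ if $u_i^2=0$, and $\lambda_i^2=0$ otherwise. The monomials $\prod\lambda_i^{\epsilon_i}z_i^{c_i}$ with $\epsilon_i\in\{0,1\}$ form a basis.

The bidegree of each generator, and that of $z^{-1}$, satisfies $w\le qd$. Hence
$$S^{d,w}\ne0\ \Longrightarrow\ w\le qd.\tag{3}$$

**Lemma 3.2.** *The graded algebra $S^{*,0}=\bigoplus_d\operatorname{Hom}_{\mathcal L}(k,k[d])$ is isomorphic to $\mathcal E_n(p)$.*

*Proof.* Every generator except $\lambda_0$ has weight divisible by $2\ell$, and $\lambda_0$ has weight $2$. So a basis monomial of weight zero has $\epsilon_0=0$.

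Let $p$ be odd. For $1\le i\le n$ put $x_i=z_{n-i}$ and $\xi_i=\lambda_{n+1-i}$. Both have weight $2q/p^i$. A monomial $\mu$ in these elements, of bidegree $(d,w)$, has fractional degree $d-w/q$ in the sense of §1. Since $w/2q\in\mathbb Z[1/p]$ and $p$ is odd, this degree is an integer exactly when $w/2q$ is an integer. Therefore
$$\mu\longmapsto\mu\,z^{-w/2q}$$
matches the monomial bases of $\mathcal E_n(p)$ and $S^{*,0}$. It preserves degrees and products.

Let $p=2$. Then $\lambda_n$ is invertible of bidegree $(1,q)$. For $1\le i<n$ put $x_i=\lambda_{n-i}$, of bidegree $(1,q/2^i)$. Write $x_n^2$ for $z_0$, which has bidegree $(2,2q/2^n)$. Every monomial of $\mathcal E_n(2)$ has even exponent of $x_n$. As before, $\mu\mapsto\mu\,\lambda_n^{-w/q}$ is the required isomorphism. ∎

## 4. The Jones–Wenzl calculation

**Lemma 4.1.** *Let $r-1\le i\le q-2$, and write $i+1=ar+s$ with $1\le a\le p-1$ and $0\le s<r$. Let $N=T(i)^{H'}$ be the subspace killed by $u_0,\dots,u_{n-1}$. Then*
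$$N=\bigoplus_{j\in I_i}N(j),$$
*where $N(j)$ is a single Jordan block for $u$ with weights $j-2(a-1)r,\dots,j-2r,j$. The kernel of $u$ on the weight space $N_0$ is $\operatorname{Hom}_{\mathcal T}(\mathbf 1,T(i))$.*

*Proof.* We have $I_i=\{ar-1+\sigma:\sigma\in\Sigma\}$ for a set $\Sigma=-\Sigma\subset[-s,s]$. By (T1), Weyl's character formula and the symmetry of $\Sigma$,
$$(1-t^{-2})\operatorname{ch}T(i)=\sum_{j\in I_i}(t^j-t^{-j-2})=(1-t^{-2ar})\sum_{j\in I_i}t^j .$$
By (1), $T(i)$ is free over $H'$, so the left side also equals $(1-t^{-2r})\operatorname{ch}N$. Hence
$$\operatorname{ch}N=\sum_{j\in I_i}\big(t^j+t^{j-2r}+\dots+t^{j-2(a-1)r}\big).$$

The elements of $I_i$ are pairwise incongruent modulo $2r$, because $s<r$. Since $u$ has weight $2r$, sorting weights modulo $2r$ decomposes $N$ into $\overline H$-modules $N(j)$. Each has the stated weights, with multiplicity one.

Let $v\in N(j)$ be a nonzero weight vector with $uv=0$. Then $E^{(c)}v=0$ for $0<c<q$. The same holds for $c\ge q$, since all weights of $T(i)$ lie strictly between $-q$ and $q$. So $v$ is a highest weight vector, and its weight lies in $I_i$ by (T1). This weight is congruent to $j$ modulo $2r$, so it equals $j$. Thus $u$ has one-dimensional kernel on $N(j)$, which is therefore a single Jordan block.

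The same argument identifies the kernel of $u$ on $N_0$ with $\operatorname{Hom}(\Delta(0),T(i))$. ∎

**Proposition 4.2.** *Let $M\in\mathcal I_n$. Then $\operatorname{Hom}_{\mathcal L}(k,M[d])=0$ for $d\ne0$, and restriction induces an isomorphism $\operatorname{Hom}_{\overline{\mathcal T}}(\mathbf 1,M)\to\operatorname{Hom}_{\mathcal L}(k,M)$.*

*Proof.* All these groups vanish for $M\in\mathcal I_{n+1}$. So we may take $M=T(i)$ as in Lemma 4.1.

The module $M$ is free, hence injective, over $H'$. The change-of-rings spectral sequence for $H=H'\otimes\overline H$ therefore shows that inflation gives an isomorphism
$$\mathrm{Ext}^*_{\overline H}(k,N)\cong\mathrm{Ext}^*_H(k,M).$$
It respects weights and multiplication by $z$. The minimal resolution of $k$ over $\overline H$ is
$$\cdots\to\overline H\langle2q+2r\rangle\xrightarrow{u}\overline H\langle2q\rangle\xrightarrow{u^{p-1}}\overline H\langle2r\rangle\xrightarrow{u}\overline H,$$
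and $z$ is its periodicity operator. By Lemma 3.1, $\operatorname{Hom}_{\mathcal L}(k,M[d])$ is the $d$-th cohomology of the complex
$$\cdots\to N_{-2q}\xrightarrow{u}N_{2r-2q}\xrightarrow{u^{p-1}}N_0\xrightarrow{u}N_{2r}\xrightarrow{u^{p-1}}N_{2q}\to\cdots,$$
with $N_0$ in degree zero.

The weights of $M$ lie strictly between $-q$ and $q$, and $2r-2q\le-q$. So only $N_0$ and $N_{2r}$ can be nonzero. The lowest weight of $N(j)$ satisfies
$$j-2(a-1)r\le(3-a)r-2<2r.$$
Hence no Jordan block starts in weight $2r$, and $u:N_0\to N_{2r}$ is surjective. Its kernel is $\operatorname{Hom}_{\mathcal T}(\mathbf 1,M)$, which equals $\operatorname{Hom}_{\overline{\mathcal T}}(\mathbf 1,M)$ by (T3). ∎

## 5. The embedding

Let $\mathcal K=K^b(\mathcal T)$ be the bounded homotopy category. Applying $F$ and restriction termwise gives exact functors
$$F:\mathcal K\to D^b(\mathcal V),\qquad R:\mathcal K\to\mathcal L.$$

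**Proposition 5.1.** *For all $X,Y\in\mathcal K$,*
$$\dim\operatorname{Hom}_{\mathcal L}(RX,RY)=\dim\operatorname{Hom}_{D^b(\mathcal V)}(FX,FY)<\infty .$$

*Proof.* By (2) and rigidity, we may assume $X=\mathbf 1$.

Let $A=\mathrm{St}_n\otimes\mathrm{St}_n^*$. Let $J=[\mathbf 1\to A]$ be the complex in degrees $0$ and $1$ given by coevaluation. The complex $J^{\otimes m}$ has $\mathbf 1$ in degree zero, and its other terms lie in $\mathcal I_n$. Projection onto degree zero therefore gives a triangle
$$Y\otimes J^{\otimes m}\to Y\to Z_m\to Y\otimes J^{\otimes m}[1]\tag{4}$$
in which all terms of $Z_m$ lie in $\mathcal I_n$. We claim that for large $m$ and $d\in\{0,1\}$,
$$\operatorname{Hom}(\mathbf 1,F(Y\otimes J^{\otimes m})[d])=0=\operatorname{Hom}_{\mathcal L}(k,R(Y\otimes J^{\otimes m})[d]).\tag{5}$$

Since $F(\mathrm{St}_n)\ne0$ and $\mathbf 1$ is simple, the coevaluation is a monomorphism in $\mathcal V$. Let $C$ be its cokernel. Then $F(Y\otimes J^{\otimes m})\cong FY\otimes C^{\otimes m}[-m]$. For large $m$ this complex lies in degrees at least $2$, which gives the first equality.

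In $D^b(\mathcal M)$ we likewise have $Y\otimes J^{\otimes m}\cong Y\otimes(A/k)^{\otimes m}[-m]$. The weights of $A$ have absolute value at most $2r-2$. So this complex is an iterated extension of objects $k\langle w\rangle[e-m]$ with
$$|e|\le c,\qquad|w|\le c+m(2r-2),$$
where $c$ depends only on $Y$. If $S^{d+e-m,w}\neq0$, then (3) gives $-c-m(2r-2)\le q(1+c-m)$. Equivalently,
$$m(q-2r+2)\le c+q(1+c).$$
Since $q\ge2r$, this fails for large $m$. This proves (5).

By (4) and (5), we may replace $Y$ by a bounded complex $Z$ with terms in $\mathcal I_n$. Then $FZ$ is a bounded complex of injectives, so (T4) gives
$$\operatorname{Hom}(\mathbf 1,FZ)=H^0\big(\operatorname{Hom}_{\overline{\mathcal T}}(\mathbf 1,Z^\bullet)\big).$$
Filtering $Z$ by its terms gives a convergent spectral sequence
$$E_1^{a,b}=\operatorname{Hom}_{\mathcal L}(k,Z^a[b])\ \Rightarrow\ \operatorname{Hom}_{\mathcal L}(k,RZ[a+b]).$$
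By Proposition 4.2 it is concentrated in the row $b=0$, which is the complex $\operatorname{Hom}_{\overline{\mathcal T}}(\mathbf 1,Z^\bullet)$. So $\operatorname{Hom}_{\mathcal L}(k,RZ)$ is the same finite-dimensional space. ∎

Let $\mathcal K_0=K^b(\mathcal T_0)\subset\mathcal K$.

**Lemma 5.2.** *The functor $F:\mathcal K_0\to D^b(\mathcal V)$ induces an equivalence from the Verdier quotient of $\mathcal K_0$ by its kernel.*

*Proof.* The algebra $B=\operatorname{End}(\bigoplus_{i\le q-2}T(i))$ is the Ringel dual of the highest weight category of modules with weights at most $q-2$. It is quasi-hereditary, so it has finite global dimension [Do, Appendix]. Hence
$$\mathcal K_0\simeq K^b(\operatorname{proj}B)\simeq D^b(\operatorname{mod}B).$$
Let $e\in B$ be the projection onto $P$. By (T3) and (T4), $F$ corresponds to the exact functor $\operatorname{mod}B\to\operatorname{mod}eBe$ given by $M\mapsto Me$. This is a Serre quotient functor. A Serre quotient induces a Verdier quotient of bounded derived categories [Mi, Theorem 3.2]. ∎

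A related Serre quotient description of $\mathrm{Ver}_{p^n}$ is given by Newton [New, Theorem 2].

**Proof of the first assertion of Theorem B.** If $FX=0$, then Proposition 5.1 with $Y=X$ gives $RX=0$. By Lemma 5.2 there is therefore an exact $k$-linear functor
$$\Phi:D^b(\mathcal V)\to\mathcal L\quad\text{with}\quad\Phi F\cong R\text{ on }\mathcal K_0.$$
By Proposition 5.1, $\Phi$ preserves the dimensions of Hom spaces, which are finite. It remains to show that $\Phi$ is faithful.

Let $f:X\to Y$ satisfy $\Phi f=0$, and let $C$ be its cone. Then $\Phi C\cong\Phi Y\oplus\Phi X[1]$. Consequently
$$\dim\operatorname{Hom}(X,C)=\dim\operatorname{Hom}(X,Y)+\dim\operatorname{Hom}(X,X[1]).$$
In the exact sequence $\operatorname{Hom}(X,Y)\to\operatorname{Hom}(X,C)\to\operatorname{Hom}(X,X[1])$, the first map must then be injective. It kills $f$, so $f=0$. ∎

Together with Lemma 3.2, this gives isomorphisms of graded algebras
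$$\mathrm{Ext}^*_{\mathcal V}(\mathbf 1,\mathbf 1)\cong S^{*,0}\cong\mathcal E_n(p)\tag{6}$$
in both the classical and the mixed case.

## 6. Compatibility with the inclusions

From now on $\zeta=1$. In this section we display the dependence on $n$ by a subscript, so $\mathcal V_n=\mathrm{Ver}_{p^{n+1}}$.

Let $\mathcal U_n$ be the category of $SL_2$-modules $M$ for which $M\otimes\mathrm{St}_n$ is tilting. We use the following parts of [New, Theorem 1].

- The functor $F_n$ extends to $\mathcal U_n$, and sends bounded exact sequences in $\mathcal U_n$ to exact sequences.
- The Frobenius twist $\mathrm{Fr}$ maps $\mathcal U_{n-1}$ to $\mathcal U_n$, and the inclusion $\iota:\mathcal V_{n-1}\to\mathcal V_n$ satisfies $\iota F_{n-1}\cong F_n\mathrm{Fr}$.

Let $\mathcal C_n$ be the category of $SL_2$-modules with weights at most $p^{n+1}-2$. We recall why $\mathcal C_n\subset\mathcal U_n$. If $j=\sum_{t\le n}j_tp^t$ in base $p$, Steinberg's theorem gives, for the simple module $L(j)$,
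$$\mathrm{St}_n\otimes L(j)\cong\bigotimes_{t<n}\big(\mathrm{St}_1\otimes L(j_t)\big)^{(t)}\otimes L(j_n)^{(n)}.$$
Each $\mathrm{St}_1\otimes L(j_t)$ is a sum of modules $T(b)$ with $p-1\le b\le2p-2$. The product is thus tilting, by Donkin's formula $T(b)\otimes T(c)^{(1)}\cong T(b+pc)$. Extensions of tilting modules split, so $\mathcal C_n\subset\mathcal U_n$.

Hence $F_n$ is exact on $\mathcal C_n$. Since $\mathcal C_n$ is a highest weight category with tilting modules $\mathcal T_0$, the functor $\mathcal K_0\to D^b(\mathcal C_n)$ is an equivalence. It follows that
$$\Phi_nF_n\cong R_n\quad\text{on }D^b(\mathcal C_n),\tag{7}$$
where $R_n$ again denotes restriction.

**End of the proof of Theorem A.** The assertion about inclusions is trivial for $n=1$, so let $n\geq2$.

The Frobenius twist corresponds under restriction to a monoidal functor $\mathrm{Fr}:\mathcal M_{n-1}\to\mathcal M_n$. This functor multiplies weights by $p$ and inflates along $u_0\mapsto0$, $u_{i+1}\mapsto u_i$. On cohomology it sends $\lambda_i\mapsto\lambda_{i+1}$ and $z_i\mapsto z_{i+1}$. In particular it sends $z$ to $z$, so it induces a functor $\mathcal L_{n-1}\to\mathcal L_n$.

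The Frobenius twist maps $\mathcal C_{n-1}$ into $\mathcal C_n$. By (7), on $D^b(\mathcal C_{n-1})$ we have
$$\Phi_n\iota F_{n-1}\cong\Phi_nF_n\mathrm{Fr}\cong R_n\mathrm{Fr}\cong\mathrm{Fr}\,R_{n-1}\cong\mathrm{Fr}\,\Phi_{n-1}F_{n-1}.$$
Since $F_{n-1}$ is a Verdier quotient functor, $\Phi_n\iota\cong\mathrm{Fr}\,\Phi_{n-1}$.

In the notation of Lemma 3.2, $\mathrm{Fr}$ sends $x_i$ to $x_i$ and $\xi_i$ to $\xi_i$. For $p=2$ we use here that $z_0=\lambda_0^2$, so that $x_i=\lambda_{n-i}$ for all $i\le n$. Thus, under (6), $\iota$ induces the standard inclusion $\mathcal E_{n-1}(p)\subset\mathcal E_n(p)$. ∎

Full faithfulness, (7) and Lemma 3.1 also give a formula with coefficients.

**Corollary 6.1.** *For $M,N\in\mathcal C_n$, the space $\mathrm{Ext}^*_{\mathcal V_n}(F_nM,F_nN)$ is the weight zero part of $\mathrm{Ext}_H^*(M,N)[z^{-1}]$.*

## 7. Stratification

### 7.1. The monoidal structure of $\Phi$

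We now give our triangulated categories their usual enhancements as stable $\infty$-categories. We use two standard universal properties, each with and without symmetric monoidal structures.

- For an additive category $\mathcal A$, exact functors from $K^b(\mathcal A)$ to a stable $\infty$-category correspond by restriction to additive functors from $\mathcal A$ (see [Ao] and [Lu, §4.8.1]).
- The Verdier quotient by a thick tensor ideal is universal among exact functors killing that ideal [NS, §I.3].

As $\zeta=1$, the category $\mathcal M$ is symmetric and $\mathcal N$ is a tensor ideal. So $\mathcal L$ and $R$ are symmetric monoidal.

**End of the proof of Theorem B.** For $M,N\in\mathcal T$ and $d<0$, Proposition 5.1 gives $\operatorname{Hom}_{\mathcal L}(RM,RN[d])=0$. The full subcategory of $\mathcal L$ on the objects $RM$ therefore has discrete mapping spaces. It is thus an ordinary symmetric monoidal category.

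Since $R$ kills $\mathcal I_{n+1}$, it induces a symmetric monoidal functor $\overline{\mathcal T}\to\mathcal L$. This extends to an exact symmetric monoidal functor $K^b(\overline{\mathcal T})\to\mathcal L$. Under the equivalence $\mathcal K_0\simeq K^b(\overline{\mathcal T})$ it agrees with $R$, because the two agree on $\mathcal T_0$.

By Lemma 5.2, the symmetric monoidal functor $K^b(\overline{\mathcal T})\to D^b(\mathcal V)$ is a Verdier quotient. Hence the induced functor $\Phi$ is symmetric monoidal. ∎

The category $\mathrm{Ver}^+_{p^{n+1}}$ is a tensor subcategory and a sum of blocks of $\mathrm{Ver}_{p^{n+1}}$. So $\Phi$ restricts to a fully faithful symmetric monoidal functor on its derived category. The rest of this section applies to either choice of $\mathcal V$.

### 7.2. Comparison with a finite group scheme

Put $\mathsf T=\operatorname{Ind}D^b(\mathcal V)$, and identify $\mathcal E$ with $S^{*,0}$. Write $\operatorname{Loc}^\otimes(Y)$ for the localising tensor ideal generated by $Y$.

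We recall the support theory of [BIK]. For a specialisation-closed set $V\subset\operatorname{Spec}^h\mathcal E$ there is a triangle $\Gamma_V\mathbf 1\to\mathbf 1\to L_V\mathbf 1\to$. Here $\Gamma_V\mathbf 1$ lies in the localising ideal generated by the Koszul objects $\mathbf 1/\!/\mathfrak p$ with $\mathfrak p\in V$, and tensoring with $L_V\mathbf 1$ kills these objects. If $V,V'$ are specialisation-closed with $V\setminus V'=\{\mathfrak p\}$, put $\Gamma_{\mathfrak p}\mathbf 1=\Gamma_V\mathbf 1\otimes L_{V'}\mathbf 1$. Then
$$\operatorname{supp}X=\{\mathfrak p:\Gamma_{\mathfrak p}\mathbf 1\otimes X\ne0\}.$$

The Hopf algebra $H$ is the group algebra of the Frobenius kernel $\mathbb G_{a(n+1)}$. Let $\mathsf S$ be the quotient of the stable category of all ungraded $H$-modules by $\operatorname{Loc}^\otimes(\operatorname{cone}z)$. Its objects have supports in the open set
$$W=\{z\ne0\}\subset\operatorname{Proj}\mathrm{Ext}_H^*(k,k).$$
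This is the set of primes of $S$ that are homogeneous for the cohomological degree. We use the following theorems of [FP, BIKP], for $M,N\in\mathsf S$.

**(S1)** $\operatorname{supp}(M\otimes N)=\operatorname{supp}M\cap\operatorname{supp}N$.

**(S2)** $M\in\operatorname{Loc}^\otimes(N)$ if and only if $\operatorname{supp}M\subset\operatorname{supp}N$.

**(S3)** Each $\mathfrak q\in W$ is represented by a $\pi$-point $\alpha:K[t]/(t^p)\to H_K$ over some field extension $K/k$. This means that a homogeneous class lies in $\mathfrak q$ exactly when its restriction along $\alpha$ is nilpotent. For any such $\alpha$, we have $\mathfrak q\in\operatorname{supp}M$ if and only if $\alpha^*M_K$ is not projective.

Free modules vanish in $\mathcal L$. Hence $\operatorname{Ind}\mathcal L$ is the quotient of the stable category of all *graded* $H$-modules by $\operatorname{Loc}^\otimes(\operatorname{cone}z)$. Forgetting the grading gives a functor $g^*:\operatorname{Ind}\mathcal L\to\mathsf S$. Put
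$$f^*=g^*\circ\operatorname{Ind}\Phi:\mathsf T\to\mathsf S.$$
This is a coproduct-preserving tensor functor between rigidly-compactly generated categories. Its right adjoint $f_*$ therefore preserves coproducts and satisfies $f_*(f^*X\otimes M)\cong X\otimes f_*M$ [BDS, §2].

**Lemma 7.1.** *If $f^*X\in\operatorname{Loc}^\otimes(f^*Y)$, then $X\in\operatorname{Loc}^\otimes(Y)$. In particular, $f^*X=0$ implies $X=0$.*

*Proof.* For $C\in\mathcal L$, Lemma 3.1 and its ungraded version give
$$\operatorname{Hom}_{\mathsf S}(g^*C,k)=\bigoplus_w\operatorname{Hom}_{\mathcal L}(C,k\langle w\rangle).$$
So the right adjoint of $g^*$ sends $k$ to $\bigoplus_wk\langle w\rangle$. Since $\operatorname{Ind}\Phi$ is fully faithful, its right adjoint sends $k$ to $\mathbf 1$. Hence $\mathbf 1$ is a summand of $f_*k$, and $X$ is a summand of $f_*f^*X\cong X\otimes f_*k$.

The projection formula also shows that $f_*$ maps $\operatorname{Loc}^\otimes(f^*Y)$ into $\operatorname{Loc}^\otimes(Y)$. The lemma follows. ∎

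Define $\varphi:W\to\operatorname{Spec}^h\mathcal E$ by $\varphi(\mathfrak q)=\mathfrak q\cap\mathcal E$.

**Lemma 7.2.** *The map $\varphi$ is surjective. The support in $W$ of any graded $H$-module is a union of fibres of $\varphi$.*

*Proof.* If $s\in S$ is bihomogeneous of weight $w$, then $s^{2q}z^{-w}\in\mathcal E$. Thus $S$ is integral over the Laurent polynomial ring $\mathcal E[z^{\pm1}]$, and $\varphi$ is surjective by lying over. It also follows that $\varphi(\mathfrak q)$ determines the ideal $\mathfrak q^*$ generated by the bihomogeneous elements of $\mathfrak q$.

It therefore suffices to show, for graded $M$, that $\mathfrak q\in\operatorname{supp}M$ if and only if $\mathfrak q^*\in\operatorname{supp}M$.

Let $\alpha$ be a $\pi$-point over $K$ representing $\mathfrak q$, and let $\tau$ be an indeterminate. Let $\theta$ be the Hopf automorphism of $H_{K(\tau)}$ that multiplies weight $w$ by $\tau^w$. Then $\beta=\theta\circ\alpha_{K(\tau)}$ is a $\pi$-point. For a homogeneous cohomology class with weight decomposition $c=\sum c_w$, we have
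$$\beta^*c=\sum_w\tau^w\alpha^*c_w.$$
This is nilpotent exactly when every $\alpha^*c_w$ is nilpotent. So $\beta$ represents $\mathfrak q^*$.

The grading on $M$ gives an isomorphism $\theta^*M_{K(\tau)}\cong M_{K(\tau)}$. Hence $\beta^*M_{K(\tau)}$ is projective exactly when $\alpha^*M_K$ is. Now apply (S3). ∎

**Lemma 7.3.** *For every $X\in\mathsf T$, we have $\operatorname{supp}f^*X=\varphi^{-1}(\operatorname{supp}X)$.*

*Proof.* The object $f^*(\mathbf 1/\!/\mathfrak p)$ is a Koszul object on generators of $\mathfrak p$. Its support is therefore the preimage of the closure of $\mathfrak p$.

Let $V$ be specialisation-closed. It follows that $f^*\Gamma_V\mathbf 1$ is supported in $\varphi^{-1}V$. By (S1), $f^*L_V\mathbf 1$ is supported in the complement. These two supports cover $W=\operatorname{supp}k$, so both inclusions are equalities. Using (S1) again,
$$\operatorname{supp}f^*(\Gamma_{\mathfrak p}\mathbf 1\otimes X)=\varphi^{-1}(\mathfrak p)\cap\operatorname{supp}f^*X.$$
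By (S2) and Lemma 7.1, this set is nonempty exactly when $\mathfrak p\in\operatorname{supp}X$. Since $f^*X$ is represented by a graded module, Lemma 7.2 finishes the proof. ∎

### 7.3. Proof of Theorem C

Part (1) follows from (S1), Lemma 7.3 and the surjectivity of $\varphi$.

By (S2) and Lemmas 7.1 and 7.3,
$$\operatorname{supp}X\subset\operatorname{supp}Y\ \Longrightarrow\ X\in\operatorname{Loc}^\otimes(Y).\tag{8}$$
Let $\mathsf I$ be a localising ideal, and let $U$ be the union of the supports of its objects. Taking a coproduct, we find an object of $\mathsf I$ with support $U$. By (8), $\mathsf I=\{X:\operatorname{supp}X\subset U\}$. Every subset $U$ occurs, as the support of $\bigoplus_{\mathfrak p\in U}\Gamma_{\mathfrak p}\mathbf 1$; each summand is nonzero because $\varphi$ is surjective. This proves (2) for $\mathsf T$.

For $X\in D^b(\mathcal V)$, the module $\mathrm{Ext}^*(X,X)$ is finitely generated over $\mathcal E$ [BE2]. So $\operatorname{supp}X$ is the closed set defined by its annihilator [BIK, Theorem 5.5]. Every closed set is the support of a Koszul object.

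The compact objects in a localising ideal generated by compact objects form the thick ideal generated by those objects [Nee, Lemma 2.2]. Together with (8), this shows that thick ideals of $D^b(\mathcal V)$ correspond to specialisation-closed subsets of the noetherian space $\operatorname{Spec}^h\mathcal E$. By (1) and [Ba1, Theorem 5.2], this space is the Balmer spectrum of $D^b(\mathcal V)$.

Finally, a nonzero projective object has support $\{\mathcal E_{>0}\}$. The stable categories of $\mathcal V$ and $\operatorname{Ind}\mathcal V$ are the quotients of $D^b(\mathcal V)$ and $\mathsf T$ by the ideals generated by the projectives. Passing to these quotients removes exactly this point, and leaves $\operatorname{Proj}\mathcal E$. This proves the remaining assertions of (2) and (3). ∎
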